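\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dv}{\operatorname{div}}

\title{The Einstein Relation for Langevin Dynamics in a Random Potential via Hypocoercivity and Sensitivity Estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

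\begin{document}
\maketitle

\begin{abstract}
We study an inertial Brownian particle pulled by a constant force $F$ through a bounded smooth random potential with finite range of dependence. First, we show that in every dimension the particle has a deterministic, nonzero limiting velocity $\cV(F)$, and that the Einstein relation $\cV(F)=DF+o(|F|)$ holds, where $D$ is the effective diffusivity at zero force. The main tool is a hypocoercive energy whose constants depend neither on the realization of the potential nor on the size of the small force. Then we use this energy to estimate the sensitivity of the corrector to each of infinitely many independent random inputs. In dimensions $d\ge3$ this improves the error to $O(|F|^2\log^{d/2}(1/|F|))$.
\end{abstract}

\section{Introduction}
Consider the Langevin dynamics
\begin{equation}\label{model}
dX_t=V_t\,dt,\qquad dV_t=\big(F-\nabla U(X_t)-V_t\big)\,dt+\sqrt2\,dB_t
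\end{equation}
for $Z_t=(X_t,V_t)\in\R^d\times\R^d$, $d\geq1$. Here $B$ is a Brownian motion, $F\in\R^d$ is a constant force, and $U$ is a stationary random potential, independent of $B$ and frozen in time. Units are chosen so that the mass, the friction and the temperature equal one. The law of $Z_t$ solves a kinetic Fokker--Planck equation with the random input $U$.

Our aim is to determine how the long time motion responds to $F$. For $F=0$ the particle diffuses, with an effective diffusivity matrix $D$. For $F\ne0$ it should acquire a velocity $\cV(F)=\lim_{t\to\infty}X_t/t$. The \emph{Einstein relation} predicts that the mobility $\cV'(0)$ equals $D$. The difficulty is that $t\to\infty$ must be taken before $F\to0$, while the medium seen from the particle has no spectral gap that would justify a perturbation expansion.

For \eqref{model} with $F=0$, the central limit theorem is due to Papanicolaou and Varadhan \cite{PV}; see also \cite{Be}. Rodenhausen \cite{Ro} proved the Einstein relation for periodic potentials. For random potentials, Lebowitz and Rost \cite{LR} proved a weak form of it, in which the particle is followed only up to times of order $|F|^{-2}$. Komorowski and Olla \cite{KO} obtained the full relation for tracers in media that mix in time. In frozen media it was proved by Gantert, Mathieu and Piatnitski \cite{GMP} for reversible, uniformly elliptic diffusions, which include the overdamped limit of \eqref{model}. See \cite{MP} for steady states and \cite{GGN} for random conductances. We also recall a recent announcement, by Bou-Rabee and Xu, of an algebraic rate for such elliptic diffusions. We have not checked its precise statement and do not use it.

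The proofs in \cite{GMP,GGN,MP} rest on reversibility and on large scale estimates for elliptic and parabolic equations. The dynamics \eqref{model} is not reversible, and its noise does not act on the position. To our knowledge, the Einstein relation for \eqref{model} in a frozen random potential has remained open. We prove it in every dimension, together with the existence of $\cV(F)$. For $d\ge3$ we show that the error is quadratic in $F$, up to a logarithm.

Our starting point is the approach of Liu and Jin \cite{LJ} to kinetic equations with random inputs, which builds on \cite{MN,Vi}. One adds a mixed term to the energy and checks that the resulting estimate is uniform in the random input and in the small parameter. The same estimate then controls the sensitivity of the solution to the input. In \cite{LJ} the domain is a torus and the small parameter is the Knudsen number. Here the domain is $\R^d$, the small parameter is $|F|$, and there are infinitely many inputs. The uniform energy estimate shows that, in \emph{every} realization of $U$, the particle spreads diffusively for a time $|F|^{-2}$ and then drifts into unexplored territory. This allows us to compare averages along the trajectory with equilibrium averages, without regeneration times.

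Several other ideas are borrowed. The mixed term is of the type introduced in \cite{DMS}. Its combination with Nash's argument \cite{Na} follows \cite{BDMMS}, and the exponential weights are those of Davies \cite{Da}. Absolute continuity on half-spaces was used by Rassoul-Agha \cite{RA} to prove laws of large numbers. The passage from sensitivity estimates to corrector bounds follows the strategy of \cite{GO,GNO} for elliptic equations, and Lemma \ref{poin} is a variant of the kinetic Poincar\'e inequality of \cite{AAMN}.

Section \ref{s2} contains the framework, the assumptions and the results. The hypocoercivity estimates are derived in section \ref{s3}. Section \ref{s4} proves the existence of the velocity and the Einstein relation, and section \ref{s5} proves the rate. Section \ref{s6} concludes, and two auxiliary estimates are proved in the appendix.

\section{General Framework and Main Results}\label{s2}

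\subsection{The Basic Setup}
Write $z=(x,v)$, let $M(v)$ be the standard Gaussian density, and put
\[
d\pi=e^{-U(x)}M(v)\,dx\,dv,\qquad \Pi g=\int gM\,dv .
\]
The norm of $L^2(\pi)$ is $\|\cdot\|_\pi$. The generator of \eqref{model} is
\[
\cL_F=\cS+\cT+F\cdot\nabla_v,\qquad \cS=\Delta_v-v\cdot\nabla_v,\qquad \cT=v\cdot\nabla_x-\nabla U\cdot\nabla_v ,
\]
and $\cL=\cL_0$. In $L^2(\pi)$, $\cT$ is antisymmetric and $\cS=-\nabla_v^*\nabla_v$.

For fixed $U$, we denote by $P_z$ and $E_z$ the law and expectation of the process started at $z$. The law and expectation of $U$ are $\bP$ and $\bE$. We set $\mathbb E=\bE E_0$ and $\mathbb P=\bE P_0$, the particle starting at $z=0$.

A \emph{stationary field} is a measurable function with $g(U,x,v)=g(U(x+\cdot),0,v)$. Let $\bP_*$ be the probability measure proportional to $e^{-U(0)}\bP(dU)M(v)dv$. Stationary fields are identified with functions of $(U,v)$, and $\cH=L^2(\bP_*)$ has inner product $\la\cdot,\cdot\ra$ and mean $\la g\ra=\la g,1\ra$. The \emph{effective diffusivity} is
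\begin{equation}\label{Ddef}
D=\lim_{t\to\infty}\frac1{2t}\int E_{(0,v)}[X_t\otimes X_t]\,d\bP_*\qquad(F=0).
\end{equation}
The existence of this limit is known \cite{PV} and is part of Lemma \ref{eq} below.

\subsection{Assumptions on the Random Potential}
\noindent{\bf H1.} $\bP$ is invariant under translations. It is carried by the set $\Omega$ of smooth functions with $\sup|\nabla^nU|\le\Lambda_n$ for all $n\ge0$, where the $\Lambda_n$ are given constants.

\smallskip\noindent{\bf H2.} There is $R\geq1$ such that the restrictions of $U$ to any two sets at distance larger than $2R$ are independent.

\smallskip\noindent For the rate we use the following stronger form of {\bf H2}.

\smallskip\noindent{\bf H3.} $U$ is a measurable function of independent random inputs $(\zeta_j)_{j\in\mathbb Z^d}$, and $U(x)$ depends only on the $\zeta_j$ with $|j-x|\le R$.

\smallskip
All three assumptions hold, for instance, if $U$ is the convolution of a function in $C_c^\infty$ with the indicator of a Poisson union of unit balls. No smallness of $U$ is required.

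Fix $F_0\ge1$ and write $\ep=|F|\le F_0$. Unless indicated otherwise, the constants $c,C>0$ depend only on $d,\Lambda_0,\Lambda_1,R,F_0$, and $a\lesssim b$ means $a\le Cb$. The weight $W(v)=e^{|v|^2/8}$ satisfies $\cL_FW^p\le-W^p+C$ for $p=1,2$. Hence
\begin{equation}\label{W}
E_zW(V_t)^p\le CW(v)^p,\qquad p=1,2,\quad t\ge0 .
\end{equation}

\subsection{The Limiting Velocity and the Einstein Relation}
\begin{theorem}\label{thm1}
Assume {\bf H1} and {\bf H2}. For each $F\neq0$ there is a deterministic vector $\cV(F)$ such that, for $\bP$-almost every $U$ and every $z$,
\[
X_t/t\to\cV(F)\qquad P_z\text{-almost surely}.
\]
Moreover $F\cdot\cV(F)\ge c|F|^2$ for $|F|\le F_0$.
\end{theorem}

\begin{theorem}\label{thm2}
Assume {\bf H1} and {\bf H2}. Then $D$ is positive definite and
\[
\cV(F)=DF+o(|F|)\qquad\text{as }F\to0 .
\]
\end{theorem}

\begin{theorem}\label{thm3}
Assume {\bf H1}, {\bf H3} and $d\ge3$. Then for $0<|F|\le1/2$,
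\[
|\cV(F)-DF|\le C|F|^2\big(\log(1/|F|)\big)^{d/2}.
\]
\end{theorem}

\begin{remark}
(i) For arbitrary friction and inverse temperature $\beta$, a change of units gives $\cV'(0)=\beta D$.
(ii) The power $|F|^2$ is that of the next term in a formal expansion of $\cV$. We do not prove a matching lower bound.
\end{remark}

\section{Hypocoercivity Estimates Uniform in the Potential}\label{s3}
Everything in this section holds for each $U\in\Omega$.

\subsection{The Modified Energy}
If $h_t\,d\pi$ is the law of $Z_t$, then
\begin{equation}\label{fwd}
\partial_th=\big(\cS-\cT+F\cdot(v-\nabla_v)\big)h .
\end{equation}
For $\xi\in\R^d$ put $g=e^{\xi\cdot x}h$ and $\eta=\xi+F/2$. Then
\begin{equation}\label{tilt}
\partial_tg=\big(\cS-\cT+F\cdot(\tfrac v2-\nabla_v)+\eta\cdot v\big)g ,
\end{equation}
and $F\cdot(\frac v2-\nabla_v)$ is antisymmetric in $L^2(\pi)$. Introduce the moments
\[
\rho=\Pi g,\qquad u=\Pi(vg),\qquad \Sigma=\Pi\big((v\otimes v-I)g\big).
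\]
By the Gaussian Poincar\'e inequality, at each $x$,
\begin{equation}\label{GP}
|u|^2+|\Sigma|^2\lesssim\Pi|g-\rho|^2\le\Pi|\nabla_vg|^2 .
\end{equation}
Finally define
\[
\Psi=(\nabla-\tfrac F2)(1-\Delta)^{-1}\rho,\qquad
\cN(\rho)=\|\Psi\|_{H^1}^2=\int\frac{|k|^2+\ep^2/4}{1+|k|^2}\,|\hat\rho(k)|^2dk .
\]

\begin{lemma}\label{hypo}
For all $\eta$, solutions of \eqref{tilt} satisfy
\begin{equation}\label{basic}
\frac d{dt}\|g\|_\pi^2\le-\|\nabla_vg\|_\pi^2+4|\eta|^2\|g\|_\pi^2 .
\end{equation}
There is $\kappa_0>0$ such that $\cE=\|g\|_\pi^2+\kappa_0\int u\cdot\Psi\,dx$ lies between $\frac12\|g\|_\pi^2$ and $2\|g\|_\pi^2$ and, for $|\eta|\le F_0$,
\begin{equation}\label{hyp}
\frac{d\cE}{dt}\le-c\big(\|\nabla_vg\|_\pi^2+\cN(\rho)\big)+C|\eta|^2\cE .
\end{equation}
\end{lemma}
\begin{proof}
We compute with initial data in $C_c^\infty$. The integrated inequalities used below extend to general data by density. Since $\int(\eta\cdot v)g^2d\pi=2\int g\,\eta\cdot\nabla_vg\,d\pi$, Young's inequality gives \eqref{basic}.

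Put $A=\nabla U-F/2+\eta$, a bounded vector field. The moments of \eqref{tilt} obey
\begin{equation}\label{mom}
\partial_t\rho=-\dv u+A\cdot u,\qquad
\partial_tu=-(\nabla-\tfrac F2)\rho+\eta\rho-\dv\Sigma+\Sigma A-u .
\end{equation}
We have $\int(\nabla-\frac F2)\rho\cdot\Psi\,dx=\cN(\rho)$, and the first equation gives $\|\partial_t\Psi\|_{L^2}\lesssim\|u\|_{L^2}$. Therefore
\[
\frac d{dt}\int u\cdot\Psi\,dx\le-\cN+C\cN^{1/2}\big(|\eta|\|\rho\|_{L^2}+\|\Sigma\|_{L^2}+\|u\|_{L^2}\big)+C\|u\|_{L^2}^2 .
\]
By \eqref{GP} and the boundedness of $U$, the right side is at most
\[
-\tfrac12\cN+C\|\nabla_vg\|_\pi^2+C|\eta|^2\|g\|_\pi^2 .
\]
Multiply by a small $\kappa_0$ and add \eqref{basic}. The equivalence of $\cE$ and $\|g\|_\pi^2$ follows from $\cN\lesssim\|\rho\|_{L^2}^2$.
\end{proof}

\subsection{Diffusive Spreading}
Let $h_t$ now be the density of $Z_t$ with respect to $\pi$ under $P_z$. It is a function of $z'=(x',v')$, and we write $y=x'-x$.

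\begin{proposition}\label{spread}
There is a constant $C_1$ such that, for every $K\ge0$,
\begin{align}
\int h_t^2\,e^{K|y|/\sqrt t}\,d\pi&\le C_KW(v)^2\,t^{-d/2}e^{C_1\ep^2t}\qquad(t\ge2),\label{L2}\\
E_z\,e^{K|X_t-x|/\sqrt t}&\le C_KW(v)\,e^{C_1\ep^2t}\qquad(t>0).\label{expm}
\end{align}
\end{proposition}
\begin{proof}
The appendix shows that
\begin{equation}\label{short}
\int h_2^2\,e^{K|y|}\,d\pi\le C_KW(v)^2 .
\end{equation}
Take first $\xi=0$, so that $g=h$, $\eta=F/2$ and $\|\rho\|_{L^1}\lesssim1$. Splitting the frequencies at $|k|=r\le1$ gives $\|\rho\|_{L^2}^2\le Cr^d+2r^{-2}\cN$. By \eqref{GP} and \eqref{hyp},
\[
\cE'\le-cr^2\cE+Cr^{d+2}+C\ep^2\cE .
\]
Choose $r^2=L/(t+L)$ with $cL=1+d/2$. Then $(t+L)^{1+d/2}e^{-C\ep^2t}\cE$ has derivative bounded above by a constant. This proves \eqref{L2} for $K=0$, with some $C_1\geq2$.

For a unit vector $\theta$ set
\[
n(t)=W(v)^{-2}t^{d/2}e^{-C_1\ep^2t}\big\|e^{K\theta\cdot y/\sqrt t}h_t\big\|_\pi^2 .
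\]
By \eqref{basic} with $\xi=K\theta/\sqrt t$,
\[
\big\|e^{K\theta\cdot y/\sqrt t}h_{2t}\big\|_\pi^2\le e^{8K^2+2\ep^2t}\big\|e^{K\theta\cdot y/\sqrt t}h_t\big\|_\pi^2 .
\]
H\"older's inequality between this bound and the case $K=0$ gives $n(2t)\le C_Kn(t)^{1/\sqrt2}$. On $[2,4]$, $n$ is bounded by \eqref{short} and \eqref{basic}. Hence $n\le C_K$ on $[2,\infty)$. Summing over $\theta=\pm e_i$ proves \eqref{L2}, since $K$ is arbitrary.

For $t\geq2$, \eqref{expm} follows from \eqref{L2} by the Cauchy--Schwarz inequality. For $t\le2$, use $|X_t-x|\le t\sup_{s\le2}|V_s|$ and $|V_s|\le|v|+C+|\Xi_s|$, where $\Xi_s=\sqrt2\int_0^se^{r-s}dB_r$ is a Gaussian process.
\end{proof}

\subsection{Estimates on the Trajectories}
Let $F\ne0$, and put
\[
\tau=4+\ep^{-2},\qquad \Delta_t=\ep\sup_{t\le r\le t+\tau}|X_r-X_t| .
\]
Note that $1\le\ep^2\tau\le C$.

\begin{proposition}\label{paths}
There are $\kappa,c_1>0$ such that, for all $s,t,a\geq0$, all integers $m\ge1$ and all functions $g\ge0$,
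\begin{align}
&E_ze^{\kappa\Delta_t}\le CW(v),\label{pa}\\
&E_ze^{-F\cdot(X_t-x)/2}\le CW(v)e^{-c_1\ep^2t},\label{pb}\\
&P_z\Big(\inf_{r\ge0}F\cdot(X_r-x)\le-a\Big)+P_z\Big(\sup_{r\le s}F\cdot(X_r-X_s)\ge a\Big)\le CW(v)e^{-ca},\label{pc}\\
&E_zg(Z_{m\tau})\le CW(v)^2\Big(\ep^d\int g^2e^{-\kappa\ep|y|/m}d\pi\Big)^{1/2}.\label{pd}
\end{align}
\end{proposition}
\begin{proof}
\emph{Proof of \eqref{pa}.} Let $Y_r=X_{t+r\tau}/\sqrt\tau$ for $r\in[0,1]$, and
\[
\Gamma=\iint_{[0,1]^2}\exp\big(|Y_r-Y_{r'}|/|r-r'|^{1/2}\big)\,dr\,dr' .
\]
By \eqref{expm}, \eqref{W} and the Markov property, $E_z\Gamma\le CW(v)$. The Garsia--Rodemich--Rumsey lemma \cite{GRR} gives
\[
\sup_r|Y_r-Y_0|\le8\int_0^1\log(4\Gamma/r^2)\,d\sqrt r\le8\log\Gamma+C .
\]
This proves \eqref{pa} whenever $8\kappa\ep\sqrt\tau\le1$.

\emph{Proof of \eqref{pb}.} For $t\le\tau$ use \eqref{expm}. For $t\geq\tau$, observe that $\cN\ge c\ep^2\|\rho\|_{L^2}^2$. Thus \eqref{hyp} gives $\cE'\le-c\ep^2\cE$ when $|\eta|\le\kappa_1\ep$, for a small constant $\kappa_1$. Take $\eta=\pm\kappa_1\ep e_i$, start at time $\tau$ using \eqref{L2}, and sum over these $2d$ choices:
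\[
\int h_t^2\,e^{-F\cdot y+c\ep|y|}\,d\pi\le CW(v)^2\ep^de^{-c\ep^2t}.
\]
The Cauchy--Schwarz inequality gives \eqref{pb}.

\emph{Proof of \eqref{pc}.} Suppose $F\cdot(X_r-x)\le-a$ for some $r\in[n\tau,(n+1)\tau]$. Then
\[
F\cdot(X_{n\tau}-x)\le c_1n-a/2\qquad\text{or}\qquad\Delta_{n\tau}\ge c_1n+a/2 .
\]
By \eqref{pb} and \eqref{pa}, this has probability at most $CW(v)e^{-c(a+n)}$. Sum over $n$. For the second probability, cover $[0,s]$ by the intervals $[r_n,r_n+\tau]$, where $r_n=(s-(n+1)\tau)_+$ and $0\le n\le s/\tau$. Since $s-r_n\ge n\tau$, the same argument applies to $F\cdot(X_s-X_{r_n})$ and $\Delta_{r_n}$, by the Markov property and \eqref{W}.

\emph{Proof of \eqref{pd}.} Let $Z^-=(X^-,V^-)=Z_{(m-1)\tau}$. By \eqref{L2} at time $\tau$,
\begin{align*}
E_{Z^-}g(Z_\tau)&\le CW(V^-)\Big(\ep^d\int g^2e^{-\kappa\ep|x'-X^-|/m}d\pi\Big)^{1/2}\\
&\le CW(V^-)\,e^{\kappa\ep|X^--x|/(2m)}\Big(\ep^d\int g^2e^{-\kappa\ep|y|/m}d\pi\Big)^{1/2}.
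\end{align*}
By convexity, $e^{\kappa\ep|X^--x|/m}\le\frac1m\sum_{n<m}e^{\kappa\Delta_{n\tau}}$. Now use the Cauchy--Schwarz inequality, \eqref{W} and \eqref{pa}.
\end{proof}

\section{Proof of Theorem \ref{thm1} and Theorem \ref{thm2}}\label{s4}

\subsection{From Equilibrium Averages to Averages along the Trajectory}
We say that a stationary field $g$ has \emph{depth} $a$ if $g(U,x,v)$ depends on $U$ only through its restriction to the half-space $\{x':F\cdot(x'-x)\ge-a\}$. Put $c_0=c_1/4$.

\begin{lemma}\label{transfer}
Assume {\bf H1}, {\bf H2} and $F\neq0$. There is a constant $m_0$ with the following property. If $m\ge m_0$ is an integer and $g$ is a stationary field of depth $c_0m$ with $0\le g\le A\,W(v)$, then
\[
\mathbb E\,g(Z_t)\le C\big(Ae^{-cm}+m^{d/2}\|g\|_\cH\big)\qquad\text{for all }t\ge m\tau .
\]
\end{lemma}
\begin{proof}
Let $a=c_0m$, $s=t-m\tau$, and
\[
\mathcal G=\Big\{\sup_{r\le s}F\cdot(X_r-X_s)\le a\Big\}\cap\big\{F\cdot(X_t-X_s)\ge4a\big\}.
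\]
By \eqref{pc} and \eqref{pb}, $P_0(\mathcal G^c)\le Ce^{-ca}+Ce^{2a-c_1m}\le Ce^{-cm}$. By \eqref{W}, $\mathcal G^c$ contributes at most $CAe^{-cm}$ to $\mathbb Eg(Z_t)$.

Tile $\R^d$ with cubes $Q$ of diameter $1/\ep$ and centers $x_Q$, and write $\ell_Q(x')=F\cdot(x'-x_Q)$. The Markov property at time $s$ and \eqref{pd} give
\[
E_0[g(Z_t);\,\mathcal G,\,X_s\in Q]\le Cw_QY_Q,
\]
where
\begin{align*}
w_Q&=E_0\Big[W(V_s)^2;\ X_s\in Q,\ \sup_{r\le s}\ell_Q(X_r)\le a+1\Big],\\
Y_Q^2&=\ep^d\int_{\ell_Q(x')\ge4a-1}g^2\,e^{-\kappa\ep|x'-x_Q|/m}M(v')\,dx'dv' .
\end{align*}
The variable $w_Q$ depends only on $U$ in $\{\ell_Q\le a+1\}$, and $Y_Q$ only on $U$ in $\{\ell_Q\ge3a-1\}$. These sets are at distance $(2a-2)/\ep$, which exceeds $2R$ for $m\ge m_0$. So $w_Q$ and $Y_Q$ are independent. Stationarity gives $\bE Y_Q^2\lesssim m^d\|g\|_\cH^2$, and \eqref{W} gives $\sum_Qw_Q\le C$. Summing over $Q$ finishes the proof.
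\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
For a Borel set $S\subset\R^d$, let $\mathcal A$ be the event that $X_t/t$ converges to a point of $S$. Define the stationary fields
\[
p=P_z(\mathcal A),\qquad p_a=P_z\big(\mathcal A,\ F\cdot(X_t-x)>-a\text{ for all }t\big).
\]
The field $p_a$ has depth $a$. By \eqref{pc}, $p_a\uparrow p$ as $a\to\infty$.

Let $E^{\rm free}_z$ refer to \eqref{model} with $U=0$ and $F=0$. The drift $F-\nabla U$ is bounded. By Girsanov's theorem, the laws of the two processes on $[0,1]$ are equivalent, and the density and its inverse have bounded moments of every order. In particular $Z_1$ has a positive density, and
\begin{equation}\label{gir}
E_z\phi(Z_1)\ge c\big(E_z^{\rm free}\phi(Z_1)\big)^2\qquad\text{for }0\le\phi\le1 .
\end{equation}

\emph{Step 1: if $\la p\ra>0$, then $p(U,\cdot)\equiv1$ for almost every $U$.}
Choose $a$ with $\la p_a\ra>0$ and set
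\[
w(U,z)=E^{\rm free}_z\big[p_a(U,Z_1);\ F\cdot(X_1-x)\ge0\big].
\]
This field has depth $a$. By {\bf H2}, $\bP$ is ergodic, so almost surely $p_a(U,\cdot)$ does not vanish almost everywhere on $\{F\cdot x'\geq0\}\times\R^d$. Thus $w>0$ $\bP_*$-almost everywhere. Since $p=E_zp(Z_1)$, \eqref{gir} gives $p\ge cw^2$.

By the martingale convergence theorem, $p(Z_t)\to1_{\mathcal A}$ almost surely. Fatou's lemma and Lemma \ref{transfer}, applied to $1_{\{w<\delta\}}$, give for all large $m$
\[
\mathbb P(\mathcal A^c)\le\liminf_{t\to\infty}\mathbb P\big(w(Z_t)<\delta\big)\le C\big(e^{-cm}+m^{d/2}\bP_*(w<\delta)^{1/2}\big).
\]
Let $\delta\to0$ and then $m\to\infty$. We get $p(U,0)=1$ almost surely. The identity $p=E_zp(Z_1)$ at $z=0$ shows that $p(U,\cdot)=1$ almost everywhere. The same identity then shows this everywhere.

\emph{Step 2: $\la p\ra>0$ for $S=\R^d$.}
The set $\Omega$ is compact for the $C^\infty_{\rm loc}$ topology. The process $(U(X_t+\cdot),V_t)$ is Feller on $\Omega\times\R^d$, and its laws under $\mathbb P$ are tight by \eqref{W}. A limit point $\nu$ of their time averages is an invariant probability measure, with $\int W\,d\nu<\infty$. Under $\nu$, $X_t/t=t^{-1}\int_0^tV_s\,ds$ converges almost surely by Birkhoff's theorem. Hence $\int p_a\,d\nu>0$ for some $a$.

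Let $g$ be a continuous function, with values in $[0,1]$, of $v$ and of the restriction of $U$ to $\{F\cdot x'\ge-a\}$. Lemma \ref{transfer} gives, for all large $m$,
\[
\int g\,d\nu\le C\big(e^{-cm}+m^{d/2}\|g\|_\cH\big).
\]
By density in $L^2(\nu+\bP_*)$, this extends to Borel functions of the same variables, and so to $p_a$. If $\la p_a\ra$ were zero, letting $m\to\infty$ would give $\int p_a\,d\nu=0$, a contradiction.

\emph{Step 3: conclusion.}
By Steps 1 and 2, $X_t/t$ converges almost surely. By Step 1, the law $S\mapsto\la p\ra$ of its limit takes only the values $0$ and $1$, so it is a Dirac mass at a point $\cV(F)$. Apply Step 1 to $S=\{\cV(F)\}$ to get the stated convergence. By \eqref{W}, $X_t/t$ is bounded in $L^2(\mathbb P)$, so
\begin{equation}\label{mean}
\cV(F)=\lim_{t\to\infty}\mathbb EX_t/t,\qquad|\cV(F)|\le C .
\end{equation}
Jensen's inequality in \eqref{pb} now gives $F\cdot\cV(F)\ge2c_1\ep^2$. \qed

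\subsection{The Correctors}
Let $\mathcal C$ be the class of stationary fields that are smooth in $z$, with each derivative bounded by a polynomial in $|v|$ uniformly in $U$. It is dense in $\cH$. Differentiating the flow of \eqref{model} shows that it is invariant under the Markov semigroup. On $\mathcal C$, integration by parts and stationarity give
\begin{equation}\label{alg}
\la\cL f,g\ra+\la f,\cL g\ra=-2\la\nabla_vf,\nabla_vg\ra,\qquad\la\cL f,Jg\ra=\la f,J\cL g\ra,
\end{equation}
where $Jg(v)=g(-v)$. In particular $\la\cL_Ff,f\ra\le\frac{\ep^2}4\|f\|_\cH^2$. So $\cL_F$ generates a semigroup on $\cH$ with core $\mathcal C$. Its domain does not depend on $F$, \eqref{alg} holds on this domain, and
\begin{equation}\label{res}
\|(\mu-\cL_F)^{-1}\|_{\cH\to\cH}\le2/\mu\qquad\text{for }\mu\ge\ep^2,\ \mu>0 .
\end{equation}

Put $C_0=2C_1+4$. For $0<\mu\le1$ with $C_0\ep^2\le\mu$, define the corrector
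\begin{equation}\label{chi}
\chi^F_\mu=(\mu-\cL_F)^{-1}v=\mu\int_0^\infty e^{-\mu t}E_z[X_t-x]\,dt ,
\end{equation}
with components $\chi^F_{i,\mu}$. For each $U$ it is smooth in $z$, by H\"ormander's theorem. From \eqref{expm} and from the energy identity, respectively,
\begin{equation}\label{chib}
|\chi_\mu^F|\le C\mu^{-1/2}W(v),\qquad\|\nabla_v\chi^F_\mu\|_\cH\le C .
\end{equation}
The next lemma concerns $F=0$. It is essentially contained in \cite{PV}, and a proof is given in the appendix.

\begin{lemma}\label{eq}
As $\mu\to0$, $\mu\|\chi_\mu^0\|_\cH^2\to0$, $\nabla_v\chi^0_{i,\mu}$ converges in $\cH$ to a vector field $G_i$, and $\mu(\mu-\cL)^{-1}g\to\la g\ra$ in $\cH$ for every $g\in\cH$. The limit \eqref{Ddef} exists, and $D_{il}=\la G_i,G_l\ra=\la(G_i)_l\ra$. For $\mu,\lambda\in(0,1]$,
\begin{equation}\label{flip}
\la v_l,\chi^0_{i,\mu}\ra-\la v_i,\chi^0_{l,\lambda}\ra=(\mu-\lambda)\la\chi^0_{i,\mu},J\chi^0_{l,\lambda}\ra .
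\end{equation}
\end{lemma}

\subsection{Proof of Theorem \ref{thm2}}
Let $\ep>0$ be small, $\mu=C_0\ep^2$, $\chi=\chi_\mu^F$ and $b=\mu\chi-DF$. We first show that for all $m\ge m_0$,
\begin{equation}\label{key}
|\cV(F)-DF|\le C\big(\ep e^{-cm}+m^{d/2}\|b\|_\cH\big).
\end{equation}
Since $\cL_F\chi=\mu\chi-v$,
\[
E_0X_t-tDF=\int_0^tE_0b(Z_s)\,ds+\chi(0)-E_0\chi(Z_t).
\]
By \eqref{mean}, \eqref{chib} and \eqref{W}, it is enough to bound $\limsup_{t\to\infty}\mathbb E|b(Z_t)|$.

Let $\sigma$ be the first time at which $F\cdot(X_t-x)=-c_0m$. Define $\tilde\chi$ by the integral in \eqref{chi} with $X_{t\wedge\sigma}$ in place of $X_t$. Then $\tilde\chi$ has depth $c_0m$. By \eqref{pa},
\[
E_z\sup_{r\le t}|X_r-x|^2\lesssim W(v)\ep^{-2}(1+\ep^2t)^2,
\]
and by \eqref{pc}, $P_z(\sigma<\infty)\lesssim W(v)e^{-cm}$. The Cauchy--Schwarz inequality gives
\[
\mu|\chi-\tilde\chi|\le\omega:=C\ep e^{-cm}W(v).
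\]
The field $g=(|\mu\tilde\chi-DF|-\omega)_+$ has depth $c_0m$, and it satisfies
\[
g\le|b|\le g+2\omega,\qquad|b|\le C\ep W(v).
\]
Lemma \ref{transfer} and \eqref{W} now yield \eqref{key}.

Next we show that $\|b\|_\cH=o(\ep)$. Fix a component $i$, and let
\[
q=F\cdot G_i-(DF)_i,\qquad\psi=(\mu-\cL)^{-1}q .
\]
The field $q$ is linear in $F$ and has mean zero. Lemma \ref{eq} gives $\mu\|\psi\|_\cH=o(\ep)$, uniformly in the direction of $F$. Hence $\|\nabla_v\psi\|_\cH^2\le\|q\|_\cH\|\psi\|_\cH=o(1)$. Consequently
\[
(\mu-\cL_F)\Big(\chi^0_{i,\mu}+\psi+\frac{(DF)_i}\mu\Big)=v_i+F\cdot\big(G_i-\nabla_v\chi^0_{i,\mu}-\nabla_v\psi\big)=v_i+o(\ep)
\]
in $\cH$. By \eqref{res} and Lemma \ref{eq}, $b_i=\mu\chi^0_{i,\mu}+\mu\psi+o(\ep)=o(\ep)$.

Divide \eqref{key} by $\ep$, let $\ep\to0$, and then let $m\to\infty$. This is the Einstein relation. The symmetric matrix $D$ is positive definite because $F\cdot\cV(F)\ge c|F|^2$. \qed

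\section{Sensitivity to the Random Inputs and the Rate of Convergence}\label{s5}
Throughout this section we assume {\bf H1}, {\bf H3} and $d\ge3$. Theorem \ref{thm3} will follow from a bound on the fluctuations of the corrector.

\begin{proposition}\label{fluct}
There is $\mu_0>0$ such that, whenever $0<\mu\le\mu_0$ and $C_0\ep^2\le\mu$,
\[
\|\chi^F_\mu-\la\chi^F_\mu\ra\|_\cH\le C .
\]
The value $F=0$ is allowed.
\end{proposition}

Fix a component $i$ and write $f=\chi^F_{i,\mu}-\la\chi^F_{i,\mu}\ra$. By \eqref{chib},
\begin{equation}\label{feq}
(\mu-\cL_F)f=v_i-\gamma,\qquad\gamma=\mu\la\chi^F_{i,\mu}\ra,\qquad|\gamma|\lesssim\sqrt\mu .
\end{equation}
Let $p=4d$, and let $\|\cdot\|_p$ be the norm of $L^p(\bP)$. For $r\ge1$ define
\[
[g]_r(x)^2=r^{-d}\int g^2e^{-|x'-x|/r}\,d\pi,\qquad[g]_r=[g]_r(0),\qquad\cX=\|[f]_1\|_p .
\]
All the norms $\|[f]_r\|_p$ are finite by \eqref{chib}, and $\|f\|_\cH\lesssim\cX$. For a cube $Q$, $\|\cdot\|_Q$ denotes the norm of $L^2(Q\times\R^d,\pi)$.

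\subsection{Reduction to Spatial Averages}
For a function $g$ with moments $\rho,u,\Sigma$, we have in the sense of distributions
\begin{equation}\label{first}
\Pi(v\cT g)=\nabla\rho+\dv\Sigma-\Sigma\nabla U .
\end{equation}

\begin{lemma}\label{poin}
Let $Q$ be a cube of side $s\geq1$, and let $g_Q$ be the $\pi$-average of $g$ over $Q\times\R^d$. Then
\[
\|g-g_Q\|_Q\le Cs\big(\|\nabla_vg\|_Q+\|\Pi(v\cT g)\|_Q\big).
\]
\end{lemma}
\begin{proof}
Ne\v cas' inequality \cite{Ne} states, with $C=C(d)$ by scaling, that
\[
\inf_{c\in\R}\|\rho-c\|_{L^2(Q)}\le C\sup\Big\{\int\rho\,\dv\phi\,dx:\ \phi\in H^1_0(Q;\R^d),\ \|\nabla\phi\|_{L^2}\le1\Big\}.
\]
Insert the expression for $\nabla\rho$ given by \eqref{first}. Then use $\|\phi\|_{L^2}\le s$ and \eqref{GP}.
\end{proof}

For $s\ge2$ let $Q_s=[-s/2,s/2]^d$ and
\[
\Phi_s=s^{-d}\int_{Q_s\times\R^d}f\,d\pi .
\]
By stationarity, $\bE\Phi_s=0$.

\begin{lemma}\label{reduce}
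For $1\le r\le\mu^{-1/2}$ and every $U\in\Omega$,
\begin{equation}\label{cacc}
[\nabla_vf]_r\le C\big(1+r^{-1}[f]_r\big).
\end{equation}
There is a constant $L\geq1$ such that, for $2\le s\le\mu^{-1/2}/L$,
\begin{equation}\label{red}
\cX\le C\big(s+\|\Phi_s\|_p\big).
\end{equation}
\end{lemma}
\begin{proof}
Let $\varrho=r^{-d}e^{-|x|/r}$. Multiply \eqref{feq} by $f\varrho$ and integrate against $\pi$. This is justified by a cutoff in $v$ and the pointwise bound in \eqref{chib}. We obtain
\[
\mu[f]_r^2+[\nabla_vf]_r^2=\int\Big(f\,\nabla_vf\cdot(F\varrho-\nabla\varrho)+\varrho\,\partial_{v_i}f-\gamma f\varrho\Big)d\pi .
\]
Since $|\nabla\varrho|\le\varrho/r$ and $\ep\le1/r$, Young's inequality gives \eqref{cacc}.

Let $u,\Sigma$ be the moments of $f$. By \eqref{feq}, $\Pi(v\cT f)=(1+\mu)u-\Sigma F-e_i$. Tile $\R^d$ with cubes of side $s\le r$, on each of which $\varrho$ is comparable to a constant, and apply Lemma \ref{poin}. The average of $f$ over each cube is bounded by a constant times a translate of $|\Phi_s|$. Minkowski's inequality, stationarity and \eqref{cacc} give
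\[
\|[f]_r\|_p\le Cs\big(1+r^{-1}\|[f]_r\|_p\big)+C\|\Phi_s\|_p .
\]
For $r=Ls$ with $L$ large, it follows that $\|[f]_r\|_p\lesssim s+\|\Phi_s\|_p$.

Finally, take $t=r^2\le1/\mu$ in
\[
f(z)=e^{-\mu t}E_zf(Z_t)+\int_0^te^{-\mu t'}\big(E_z(V_{t'})_i-\gamma\big)\,dt' .
\]
The first term is bounded by \eqref{L2}. The second is bounded by \eqref{expm} after an integration by parts in $t'$. This gives
\[
|f(z)|\lesssim W(v)\big([f]_r(x)+r\big).
\]
Since $W\in L^2(M\,dv)$, we get $\cX\lesssim\|[f]_r\|_p+r$, and \eqref{red} follows.
\end{proof}

\subsection{The Sensitivity Estimate}
\begin{lemma}\label{sens}
For $2\le s\le\mu^{-1/2}$ we have $\|\Phi_s\|_p\le Cs^{-1/4}(1+\cX)$.
\end{lemma}
\begin{proof}
\emph{Step 1: changing one input.}
Replace $\zeta_j$ by an independent copy, and mark the resulting objects with a prime. Then $\delta=U'-U$ is supported inside the cube $Q^j$ of center $j$ and side $2R+2$, and $|\delta|+|\nabla\delta|\le C$. From \eqref{feq},
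\[
(\mu-\cL_F)(f'-f)=-\nabla\delta\cdot\nabla_vf' .
\]
Let $h_t$ solve \eqref{fwd} in the potential $U$ with $h_0=s^{-d}1_{Q_s}(x)$, and put $\psi=\int_0^\infty e^{-\mu t}h_t\,dt$. It\^o's formula gives
\begin{equation}\label{diff}
\Phi_s'-\Phi_s=\int h_0f'\,(d\pi'-d\pi)-\int\psi\,\nabla\delta\cdot\nabla_vf'\,d\pi .
\end{equation}
Define
\[
a_j=1+\|f'\|_{Q^j}+\|\nabla_vf'\|_{Q^j},\qquad
b_j=\|\nabla_v\psi\|_{Q^j}+\sqrt\mu\,\|\psi\|_{Q^j}+\|h_0\|_{Q^j}.
\]
We claim that
\begin{equation}\label{ab}
|\Phi_s'-\Phi_s|\le Ca_jb_j .
\end{equation}
This is clear for the first term of \eqref{diff}. In the second, write $\psi=(\psi-\psi_{Q^j})+\psi_{Q^j}$.

Let $\rho,u$ be the moments of $\psi$. The Laplace transform of the second equation of \eqref{mom}, with $\eta=F/2$, reads
\[
\Pi(v\cT\psi)=F\rho-(1+\mu)u .
\]
Lemma \ref{poin} then gives $\|\psi-\psi_{Q^j}\|_{Q^j}\lesssim b_j$, which handles the first part.

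For the constant part there is a cancellation. Since $d\pi=e^\delta d\pi'$ and $e^\delta-1$ is a compactly supported function of $x$,
\[
\int\nabla\delta\cdot\nabla_vf'\,d\pi=\int v\cdot\nabla(e^\delta-1)\,f'\,d\pi'=-\int(e^\delta-1)\,\cL'f'\,d\pi' .
\]
Here $\cL'f'=\mu f'-F\cdot\nabla_vf'-v_i+\gamma$, and the term $v_i$ integrates to zero. So this integral is $O(\sqrt\mu\,a_j)$. Since $\sqrt\mu\,|\psi_{Q^j}|\lesssim b_j$, \eqref{ab} follows.

\emph{Step 2: decay of the coefficients $b_j$.}
Put $t_n=2^ns^2$, $I_0=[0,t_0]$, and $I_n=[t_{n-1},t_n]$ for $n\ge1$. Let $\psi_n=\int_{I_n}e^{-\mu t}h_t\,dt$ and $\vartheta_n=e^{|x|/\sqrt{t_n}}$. We have
\begin{equation}\label{In}
\sup_{t\in I_n}\|\vartheta_nh_t\|_\pi^2+\int_{I_n}\|\vartheta_n\nabla_vh_t\|_\pi^2\,dt\lesssim t_n^{-d/2}e^{(C_1+2)\ep^2t_n}.
\end{equation}
Indeed, consider the weights $e^{\xi\cdot x}$ with $\xi=\pm\sqrt{d/t_n}\,e_l$, whose sum dominates $\vartheta_n$. At the left endpoint of $I_n$, the weighted norms are bounded directly if $n=0$. If $n\geq1$, they are bounded by \eqref{L2} and Minkowski's inequality in the starting point. Then integrate \eqref{basic} over $I_n$ to get \eqref{In}.

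Recall that $(C_1+2)\ep^2\le\mu/2$ and $\mu t_0\le1$. For $n\geq1$ we have $e^{-\mu t}\le e^{-\mu t_n/2}$ on $I_n$. Hence \eqref{In} implies
\[
\|\vartheta_n\nabla_v\psi_n\|_\pi+\sqrt\mu\,\|\vartheta_n\psi_n\|_\pi\lesssim(1+\sqrt{\mu t_n})\,e^{-\mu t_n/4}\,t_n^{\frac12-\frac d4}\lesssim t_n^{\frac12-\frac d4}.
\]
Also $\|\vartheta_0h_0\|_\pi\lesssim t_0^{-d/4}$. We can therefore write $b_j\le\sum_{n\geq0}b_{j,n}$, where for every $U$
\begin{equation}\label{bj}
\sum_jb_{j,n}^2\,e^{2|j|/\sqrt{t_n}}\le Ct_n^{1-d/2}.
\end{equation}

\emph{Step 3: summing over the inputs.}
We use the moment form of the Efron--Stein inequality \cite{BBLM}. For a bounded function $\Phi$ of independent variables and $p\ge2$,
\[
\|\Phi-\bE\Phi\|_p\le C_p\Big\|\Big(\sum_j\bE'|\Phi^{(j)}-\Phi|^2\Big)^{1/2}\Big\|_p ,
\]
where $\Phi^{(j)}$ is obtained by resampling the $j$th variable and $\bE'$ averages over the new copy. The case of countably many variables follows from the finite case by martingale convergence.

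Let $\bar a_j=(\bE'a_j^2)^{1/2}$. The potentials $U'$ and $U$ have the same law, so \eqref{cacc} with $r=1$ gives $\|\bar a_j\|_p\lesssim1+\cX$. Bounding a supremum by an $\ell^p$ sum,
\[
\Big\|\sup_j\bar a_je^{-|j|/\sqrt{t_n}}\Big\|_p\lesssim t_n^{d/(2p)}(1+\cX)=t_n^{1/8}(1+\cX).
\]
Combining this with \eqref{ab} and \eqref{bj}, and using $d\ge3$,
\[
\|\Phi_s\|_p\lesssim\sum_{n\ge0}t_n^{\frac12-\frac d4+\frac18}(1+\cX)\lesssim s^{-1/4}(1+\cX).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{fluct}]
Lemmas \ref{reduce} and \ref{sens} give $\cX\le Cs+Cs^{-1/4}(1+\cX)$. Fix $s\geq2$ with $Cs^{-1/4}\le1/2$, and set $\mu_0=(Ls)^{-2}$. Since $\cX$ is finite, $\cX\le C$.
\end{proof}

\subsection{Proof of Theorem \ref{thm3}}
By \eqref{mean} we may assume that $\mu=C_0\ep^2\le\mu_0$. Since $\la\chi^0_\lambda\ra=0$, Proposition \ref{fluct} gives $\|\chi^0_\lambda\|_\cH\le C$ for all $\lambda\le\mu_0$. Letting $\lambda\to0$ in \eqref{flip}, we find
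\[
|\la v_l,\chi^0_{i,\mu}\ra-D_{il}|\le C\mu .
\]
Next, $\chi^F_{i,\mu}-\chi^0_{i,\mu}=(\mu-\cL)^{-1}F\cdot\nabla_v\chi^F_{i,\mu}$, and $(\mu-\cL^*)^{-1}v_l=-J\chi^0_{l,\mu}$ by \eqref{alg}. Thus, by \eqref{chib},
\[
|\la v_l,\chi^F_{i,\mu}-\chi^0_{i,\mu}\ra|=|\la J\chi^0_{l,\mu},F\cdot\nabla_v\chi^F_{i,\mu}\ra|\le C\ep .
\]
Taking the mean of the corrector equation, we obtain
\[
\mu\la\chi^F_{i,\mu}\ra=\sum_lF_l\la v_l,\chi^F_{i,\mu}\ra=(DF)_i+O(\ep^2).
\]
Together with Proposition \ref{fluct}, this gives $\|b\|_\cH\le C\ep^2$. Now apply \eqref{key} with $m=m_0+\lceil c^{-1}\log(1/\ep)\rceil$. \qed

\section{Conclusion}\label{s6}
For Langevin dynamics in a bounded smooth random potential with finite range of dependence, we proved that every nonzero force produces a deterministic nonzero velocity, and that the mobility at zero force equals the diffusivity. For potentials built from independent local inputs in $d\ge3$, the error is quadratic up to a logarithm. Both results come from one hypocoercive estimate that is uniform in the potential and in the force.

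Several questions are left open: removing the logarithm, finding the rate in dimensions one and two, treating unbounded or long range correlated potentials, and tracking the constants as the friction tends to zero.

\appendix
\section{Proof of \eqref{short} and of Lemma \ref{eq}}

\noindent\emph{Proof of \eqref{short}.}
Let $q$ be the Lebesgue density of $Z_2$ for the free process, and let $\mathcal Z$ be the Girsanov density on $[0,2]$. Then
\[
h_2=e^U(q/M)\,E_z^{\rm free}[\mathcal Z\,|\,Z_2=\cdot\,].
\]
By the inequalities of Jensen and H\"older,
\[
\int h_2^2e^{K|y|}d\pi\lesssim\big(E^{\rm free}_z\mathcal Z^4\big)^{1/2}\big(E^{\rm free}_z(q/M)^4(Z_2)\big)^{1/4}\big(E_z^{\rm free}e^{4K|X_2-x|}\big)^{1/4}.
\]
The first factor is bounded, and the third is at most $C_Ke^{K|v|}$.

For the free process, $V_2$ is Gaussian with mean $\bar v=e^{-2}v$ and covariance $(1-e^{-4})I$. Given $V_2$, the position $X_2$ is Gaussian with a fixed nondegenerate covariance. So both $q$ and the density of $V_2$ are at most $Ce^{-|v'-\bar v|^2/2}$, and
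\[
E^{\rm free}_z(q/M)^4(Z_2)\lesssim\int e^{-\frac52|v'-\bar v|^2+2|v'|^2}dv'=Ce^{10|\bar v|^2}.
\]
Since $\frac52e^{-4}<\frac14$, the product of the three factors is at most $C_KW(v)^2$. \qed

\medskip\noindent\emph{Proof of Lemma \ref{eq}.}
Write $f=\chi^0_{i,\mu}$ and $g=\chi^0_{l,\lambda}$. The second identity in \eqref{alg} is \eqref{flip}. The first gives
\[
(\mu+\lambda)\la f,g\ra+2\la\nabla_vf,\nabla_vg\ra=\la v_i,g\ra+\la v_l,f\ra .
\]
In particular
\begin{equation}\label{en}
\mu\|f\|_\cH^2+\|\nabla_vf\|_\cH^2=\la\partial_{v_i}f\ra\le1 .
\end{equation}
Let the superscripts $e$ and $o$ denote the even and odd parts in $v$. Combining the two identities, we get
\[
\mu\la f^o,g^o\ra+\lambda\la f^e,g^e\ra+\la\nabla_vf,\nabla_vg\ra=\la\partial_{v_i}g\ra .
\]
The odd parts have norm at most one, by \eqref{GP} and \eqref{en}. Also $|\lambda\la f^e,g^e\ra|\le\sqrt{\lambda/\mu}$. Let $\lambda\to0$ and then $\mu\to0$ along subsequences. For any weak limit points $G_l$ of $\nabla_vg$ and $\tilde G_i$ of $\nabla_vf$, we obtain
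\[
\la\tilde G_i,G_l\ra=\la(G_l)_i\ra .
\]
For $i=l$ this implies $\|G_i\|_\cH^2=\la\tilde G_i,G_i\ra=\|\tilde G_i\|_\cH^2$, so the weak limit is unique. The right side of \eqref{en} then tends to $\|G_i\|_\cH^2$. Hence the convergence is strong and $\mu\|f\|_\cH^2\to0$. The matrix $\la G_i,G_l\ra=\la(G_l)_i\ra$ is symmetric.

Now start the process with $X_0=0$ and $(U,V_0)$ distributed according to $\bP_*$, which is invariant when $F=0$. By It\^o's formula,
\[
(X_t)_i=\sqrt2\int_0^t\nabla_vf(Z_s)\cdot dB_s+\mu\int_0^tf(Z_s)\,ds+f(Z_0)-f(Z_t).
\]
With $\mu=1/t$, this equals $\sqrt2\int_0^tG_i(Z_s)\cdot dB_s+o(\sqrt t)$ in $L^2$. So \eqref{Ddef} holds with $D_{il}=\la G_i,G_l\ra$.

Finally, suppose $\cL\phi=0$ in $\cH$. By \eqref{alg}, $\phi$ does not depend on $v$. Test the equation against $v_ie^Uk$, where $k\in\mathcal C$ is independent of $v$. This gives $\bE[\phi\,\partial_{x_i}k]=0$, so $\phi$ is translation invariant. It is therefore constant, by ergodicity. The mean ergodic theorem for contraction semigroups now shows that $\mu(\mu-\cL)^{-1}$ converges strongly to the projection onto constants. \qed

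\begin{thebibliography}{99}\small
\bibitem{AAMN} D. Albritton, S. Armstrong, J.-C. Mourrat and M. Novack, \emph{Variational methods for the kinetic Fokker--Planck equation}, Anal. PDE 17 (2024).
\bibitem{Be} G. Benabou, \emph{Homogenization of Ornstein--Uhlenbeck process in random environment}, Comm. Math. Phys. 266 (2006).
\bibitem{BBLM} S. Boucheron, O. Bousquet, G. Lugosi and P. Massart, \emph{Moment inequalities for functions of independent random variables}, Ann. Probab. 33 (2005).
\bibitem{BDMMS} E. Bouin, J. Dolbeault, S. Mischler, C. Mouhot and C. Schmeiser, \emph{Hypocoercivity without confinement}, Pure Appl. Anal. 2 (2020).
\bibitem{Da} E. B. Davies, \emph{Explicit constants for Gaussian upper bounds on heat kernels}, Amer. J. Math. 109 (1987).
\bibitem{DMS} J. Dolbeault, C. Mouhot and C. Schmeiser, \emph{Hypocoercivity for linear kinetic equations conserving mass}, Trans. Amer. Math. Soc. 367 (2015).
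\bibitem{GGN} N. Gantert, X. Guo and J. Nagel, \emph{Einstein relation and steady states for the random conductance model}, Ann. Probab. 45 (2017).
\bibitem{GMP} N. Gantert, P. Mathieu and A. Piatnitski, \emph{Einstein relation for reversible diffusions in a random environment}, Comm. Pure Appl. Math. 65 (2012).
\bibitem{GRR} A. Garsia, E. Rodemich and H. Rumsey, \emph{A real variable lemma and the continuity of paths of some Gaussian processes}, Indiana Univ. Math. J. 20 (1970).
\bibitem{GNO} A. Gloria, S. Neukamm and F. Otto, \emph{A regularity theory for random elliptic operators}, Milan J. Math. 88 (2020).
\bibitem{GO} A. Gloria and F. Otto, \emph{An optimal variance estimate in stochastic homogenization of discrete elliptic equations}, Ann. Probab. 39 (2011).
\bibitem{KO} T. Komorowski and S. Olla, \emph{On mobility and Einstein relation for tracers in time-mixing random environments}, J. Stat. Phys. 118 (2005).
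\bibitem{LR} J. L. Lebowitz and H. Rost, \emph{The Einstein relation for the displacement of a test particle in a random environment}, Stochastic Process. Appl. 54 (1994).
\bibitem{LJ} L. Liu and S. Jin, \emph{Hypocoercivity based sensitivity analysis and spectral convergence of the stochastic Galerkin approximation to collisional kinetic equations with multiple scales and random inputs}, Multiscale Model. Simul. 16 (2018).
\bibitem{MP} P. Mathieu and A. Piatnitski, \emph{Steady states, fluctuation--dissipation theorems and homogenization for reversible diffusions in a random environment}, Arch. Ration. Mech. Anal. 230 (2018).
\bibitem{MN} C. Mouhot and L. Neumann, \emph{Quantitative perturbative study of convergence to equilibrium for collisional kinetic models in the torus}, Nonlinearity 19 (2006).
\bibitem{Na} J. Nash, \emph{Continuity of solutions of parabolic and elliptic equations}, Amer. J. Math. 80 (1958).
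\bibitem{Ne} J. Ne\v cas, \emph{Sur les normes \'equivalentes dans $W^{(k)}_p(\Omega)$ et sur la coercivit\'e des formes formellement positives}, Presses de l'Universit\'e de Montr\'eal, 1966.
\bibitem{PV} G. Papanicolaou and S. R. S. Varadhan, \emph{Ornstein--Uhlenbeck process in a random potential}, Comm. Pure Appl. Math. 38 (1985).
\bibitem{RA} F. Rassoul-Agha, \emph{The point of view of the particle on the law of large numbers for random walks in a mixing random environment}, Ann. Probab. 31 (2003).
\bibitem{Ro} H. Rodenhausen, \emph{Einstein's relation between diffusion constant and mobility for a diffusion model}, J. Stat. Phys. 55 (1989).
\bibitem{Vi} C. Villani, \emph{Hypocoercivity}, Mem. Amer. Math. Soc. 202 (2009).
\end{thebibliography}
\end{document}
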